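\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{esint}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}

\begin{document}
\title[Optimal form of the improved Moser-Trudinger inequality]
{The optimal nonlinear form of the improved Moser-Trudinger inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For functions on $S^2$ with zero mean and zero moments, we find the
largest value of $\int e^{2u}$ at every level of the Dirichlet energy,
and all the extremals. For every nonzero function the resulting bound is
strictly better than the sharp inequality with coefficient $\alpha=1/2$.
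\end{abstract}
\maketitle

\section{Introduction}
Write $\fint$ for the mean value over the unit sphere
$S^2\subset\mathbf R^3$, and put $E(u)=\fint|\nabla u|^2$. The
Moser-Trudinger-Onofri inequality (\cite{Mo}, \cite{On}) reads
$$
\ln\fint e^{2u}\le E(u)+2\fint u,\qquad u\in H^1(S^2).
$$
Up to constants, its extremals are $\phi_a=-\ln(1-a\cdot x)$, $|a|<1$,
which concentrate at one point as $|a|\to1$. Such concentration is
impossible in the class
$$
O=\Big\{u\in H^1(S^2):\ \int_{S^2}u=0,\quad
\int_{S^2}e^{2u}x_i=0\ \text{ for } i=1,2,3\Big\},
$$
and Aubin \cite{Au} showed that, for every $\alpha>1/2$,
\begin{equation}\label{aubin}
\fint e^{2u}\le C_\alpha\, e^{\alpha E(u)},\qquad u\in O.
\end{equation}

Chang and Yang \cite{CY} obtained $C_\alpha=1$ for $\alpha$ near $1$. Ni
and Zhu \cite{NZ} proved \eqref{aubin} at the endpoint $\alpha=1/2$, showed
that the best constant is attained, and asked whether it equals $1$. This
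was known for axially symmetric functions (\cite{GW}, \cite{Lin1}). Gui and
Moradifam \cite{GM} proved it in general with their sphere covering
inequality:
\begin{equation}\label{gm}
I(u):=\frac12E(u)-\ln\fint e^{2u}\ge0,\qquad u\in O.
\end{equation}
There are now versions for higher moments \cite{CH}, for a nonzero center
of mass \cite{CG}, and for higher dimensions \cite{GLWY}. In all of them
the bound is an affine function of the energy.

Neither constant in \eqref{gm} can be improved. However, the coefficient
$1/2$ is dictated by functions of large energy, while the constant
$C_{1/2}=1$ is dictated by $u=0$. This leaves two questions.

\medskip
{\it\noindent (I): Given $t>0$, how large can $\ln\fint e^{2u}$ be if
$u\in O$ and $E(u)=t$?}

\medskip
{\it\noindent (II): Which functions give the largest value?}

\medskip
We answer both for every $t$. We shall see that for each $\lambda\in(4,6)$
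the equation
\begin{equation}\label{ode}
\big((1-x^2)v'\big)'+\lambda(e^v-1)=0
\end{equation}
has exactly one nonzero solution $v_\lambda\in C^\infty[-1,1]$ which is
even and convex. Let
$$
u_\lambda=\frac12\Big(v_\lambda(x_3)-\int_0^1v_\lambda\,dx\Big)\in O,
\qquad t_\lambda=E(u_\lambda).
$$
We shall also see that $t_\lambda$ decreases strictly from $\infty$ to $0$
as $\lambda$ goes from $4$ to $6$. So we can define $\Phi$ on $[0,\infty)$
by
$$
\Phi(0)=0,\qquad
\Phi(t_\lambda)=\ln\fint e^{2u_\lambda}=-\int_0^1v_\lambda\,dx .
$$

\begin{theorem}\label{th}
Every $u\in O$ satisfies
\begin{equation}\label{main}
\ln\fint e^{2u}\le\Phi\Big(\fint|\nabla u|^2\Big).
\end{equation}
Equality holds if and only if $u=0$ or $u$ is a rotation of some
$u_\lambda$. The function $\Phi$ is strictly convex, $\Phi'$ increases from
$1/3$ to $1/2$, and
\begin{equation}\label{asy}
\Phi(t)=\begin{cases}
\dfrac t3+\dfrac{2\sqrt{30}}{189}\,t^{3/2}+O(t^2)&\text{as }t\to0,\\[2ex]
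\dfrac t2-(1-\ln2)+O(te^{-t/2})&\text{as }t\to\infty.
\end{cases}
\end{equation}
\end{theorem}

Thus the minimum of $I$ over $\{u\in O:E(u)=t\}$ is $t/2-\Phi(t)$, and the
minimizer is unique up to rotation. This minimum increases strictly from
$0$ to $1-\ln2$, the number found in \cite{NZ} as a lower bound along a
blowing-up sequence of minimizers. Equivalently, the best constant
$C_{1/2}$ among functions of energy at least $t$ decreases from $1$ to
$2/e$. Since equality occurs at every energy, no better bound in terms of
$E(u)$ exists.

Without the moment condition, the theorem becomes a stability estimate for
Onofri's inequality.

\begin{corollary}\label{cor}
Let $u\in H^1(S^2)$ and $d=\inf_{|a|<1}E(u-\phi_a)$. Then
$$
E(u)+2\fint u-\ln\fint e^{2u}\ge d-\Phi(d).
$$
For every sufficiently small $d>0$, equality is attained.
\end{corollary}

The same argument applied to \eqref{gm} gives the lower bound $d/2$;
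compare \cite{Ca}.

The proof of Theorem \ref{th} leads to the mean field equation
\begin{equation}\label{mf}
\Delta v+\lambda(e^v-1)=0\quad\text{on }S^2
\end{equation}
with $2<\lambda<6$. For $2<\lambda\le4$ its only solution is $0$
(\cite{GM}; we use only the axially symmetric case \cite{GW},
\cite{Lin1}). The same is true for $\lambda=6$ \cite{CGMZ}. For
$4<\lambda<6$ there are other solutions \cite{Lin2}. In this range Shi,
Sun, Tian and Wei \cite{SSTW} proved that even solutions are axially
symmetric. Gui and Moradifam \cite{GM2} obtained axial symmetry when the
normal derivative of $v$ has a zero on every great circle, by applying the
hairy ball theorem to the differences between $v$ and its reflections. We
follow their idea with rotations by $\pi$ in place of reflections, and this
gives a first symmetry with no extra hypothesis. The second variation then
reduces the extremal problem to \eqref{ode}.

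\section{Proof of the theorem}
We first record what is needed about \eqref{ode}. The proof is independent
of the other lemmas and is given after them.

\begin{lemma}\label{lode}
For each $\lambda\in(4,6)$, \eqref{ode} has exactly one nonzero even convex
solution $v_\lambda\in C^\infty[-1,1]$. The map $\lambda\mapsto t_\lambda$
is a decreasing diffeomorphism of $(4,6)$ onto $(0,\infty)$. Moreover
$\Phi'(t_\lambda)=2/\lambda$, and \eqref{asy} holds.
\end{lemma}

In particular $\Phi$ has the properties stated in Theorem \ref{th}, and
$\Phi(t)\ge t/2-1$. For $\epsilon\in[0,1/2)$ consider
$$
J_\epsilon(u)=\Phi(E(u))+\epsilon E(u)-\ln\fint e^{2u},\qquad u\in O.
$$
If $\epsilon>0$, then $J_\epsilon\ge\frac\epsilon2E-C$ by \eqref{aubin}.
Since $\Phi$ is increasing and $u\mapsto e^{2u}$ is compact from $H^1$ to
$L^1$, $J_\epsilon$ then has a minimizer.

Let $u\ne0$ minimize $J_\epsilon$ for some $\epsilon\in[0,1/2)$, and set
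\begin{equation}\label{lam}
v=2u-\ln\fint e^{2u},\qquad
\lambda=\frac2{\Phi'(E(u))+\epsilon}\in(2,6).
\end{equation}
The Euler-Lagrange equation is $\Delta v+he^v=\lambda$, where
$h=\lambda(1-\ell)$ and $\ell$ is a linear function. As in \cite{CY} and
\cite{NZ}, we use the Kazdan-Warner identity \cite{KW}
$\int e^v\nabla h\cdot\nabla\ell=(2-\lambda)\int e^vh\ell$. It gives
$\int e^v(|\nabla\ell|^2+(\lambda-2)\ell^2)=0$, so $\ell=0$. Hence $v$ is a
real analytic solution of \eqref{mf}, and
\begin{equation}\label{mom}
\int_{S^2}e^vx_i=\int_{S^2}vx_i=0,\qquad i=1,2,3.
\end{equation}

Let $\cL=-\Delta-\lambda e^v$ and
$Q(\zeta)=\int_{S^2}(|\nabla\zeta|^2-\lambda e^v\zeta^2)$. We claim that
for $\zeta\in H^1(S^2)$,
\begin{equation}\label{stab}
\int\zeta=\int e^v\zeta=\int e^v\zeta x_i=0\quad(i=1,2,3)
\quad\Longrightarrow\quad Q(\zeta)\ge0 .
\end{equation}
Indeed, the implicit function theorem gives $a(s)=O(s^2)$ such that
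$u_s=u+\frac12(s\zeta+a(s)\cdot x)\in O$. By \eqref{mf} and \eqref{mom},
$\nabla v$ is orthogonal in $L^2$ to $\nabla\zeta$ and to $\nabla x_i$.
Therefore
$$
E(u_s)=E(u)+\frac{s^2}4\fint|\nabla\zeta|^2+O(s^3),\qquad
\ln\frac{\fint e^{2u_s}}{\fint e^{2u}}=\frac{s^2}2\fint e^v\zeta^2+O(s^3).
$$
So $J_\epsilon(u_s)-J_\epsilon(u)=s^2Q(\zeta)/(8\pi\lambda)+o(s^2)$, which
proves \eqref{stab}.

Our aim is to show that $v$ is a rotation of $v_\lambda(x_3)$. We start
with a form of the sphere covering inequality \cite{GM}. Nodal domains may
have holes, so we include the proof, which follows \cite{GHM}. It uses
Bol's inequality (\cite{Su}; see also \cite{GM}): if $\Delta U+e^U\ge0$ in
a simply connected plane domain $D$ and $\int_De^U\le8\pi$, then
$$
\Big(\int_{\partial\omega}e^{U/2}\Big)^2\ge
\frac12\Big(\int_\omega e^U\Big)\Big(8\pi-\int_\omega e^U\Big)
$$
for every smooth open set $\omega\Subset D$.

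\begin{lemma}\label{lmass}
Let $v_1\not\equiv v_2$ solve \eqref{mf} with $\lambda\ge2$, and let
$d\mu_i=\lambda e^{v_i}dA$. Let $D\subset S^2$ be an open topological disc
with $v_1=v_2$ on $\partial D$. Then $\mu_1(D)+\mu_2(D)\ge8\pi$. If
$v_1-v_2$ changes sign in $D$, then $\mu_1(D)+\mu_2(D)\ge16\pi$.
\end{lemma}

\begin{proof}
There is nothing to prove if both masses are at least $8\pi$, so let
$\mu_1(D)<8\pi$. In stereographic coordinates on $D$ we have
$d\mu_1=e^Udy$ with $\Delta U+e^U=4(\lambda-2)(1+|y|^2)^{-2}\ge0$.

Let $\omega\subset D$ be any nodal domain of $w=v_2-v_1$, and let
$\kappa=\pm1$ be the sign of $w$ there. Put
$\omega_t=\{x\in\omega:|w|>t\}$, $a(t)=\mu_1(\omega_t)$ and
$b(t)=\mu_2(\omega_t)$. Since $w$ is analytic, $a$ and $b$ are continuous,
and are $C^1$ outside a finite set. There we have
$$
b'=e^{\kappa t}a',\qquad
\int_{\partial\omega_t}|\nabla w|=\kappa(b-a),\qquad
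\int_{\partial\omega_t}\frac{e^U}{|\nabla w|}=-a'.
$$
The Cauchy-Schwarz and Bol inequalities give
$-2\kappa a'(b-a)\ge a(8\pi-a)$. This says that
$$
\kappa\big[b^2-e^{\kappa t}a^2-8\pi(b-e^{\kappa t}a)\big]
$$
is nonincreasing in $t$. It vanishes for large $t$, so it is nonnegative at
$t=0$. As $\kappa(b(0)-a(0))>0$, we get
$\mu_1(\omega)+\mu_2(\omega)\ge8\pi$. Now sum over the nodal domains in
$D$.
\end{proof}

For $n\in S^2$, let $\rho_n$ be the rotation by $\pi$ about the axis
through $\pm n$.

\begin{lemma}\label{lturn}
If $v$ solves \eqref{mf} with $2<\lambda<6$, then $v\circ\rho_n=v$ for some
$n$.
\end{lemma}

\begin{proof}
Suppose that $w_n=v-v\circ\rho_n\not\equiv0$ for all $n$. Regard
$T_nS^2=n^\perp$ as a complex line, with $i\xi=n\times\xi$. We shall
construct a continuous section of $TS^2\otimes_{\mathbf C}TS^2$ without
zeros. This is impossible, because that bundle has Euler number $4$.

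\smallskip
{\it Step 1: the possible nodal sets.} We have $w_n\circ\rho_n=-w_n$, and
$w_n$ solves an equation $\Delta w+cw=0$ with smooth $c$. At a zero $q$ of
order $m_q$, the leading Taylor term is harmonic, and the nodal set
consists of $2m_q$ arcs across which $w_n$ changes sign \cite{Ch}.

Let $N$ be the nodal set and $N^0$ its component through $n$. By Euler's
formula, $S^2\setminus N^0$ consists of $2+\sum_{q\in N^0}(m_q-1)$ open
discs. In each disc, $w_n$ has one sign outside a compact subset, so no
disc is invariant under $\rho_n$. Hence $-n\in N^0$, and the discs come in
pairs $D$, $\rho_nD$. By Lemma \ref{lmass}, the integral of $\lambda e^v$
over such a pair is at least $8\pi$, and it is at least $16\pi$ if $w_n$
has a zero in $D$. The integral over $S^2$ is $4\pi\lambda<24\pi$. So
either $N^0$ is a smooth circle, or $N=N^0$ and $\sum(m_q-1)=2$.

The orders at $\pm n$ are odd. In the second case there is therefore either
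a zero of order $3$ at one of $\pm n$, or a pair $q$, $\rho_nq$ of zeros of
order $2$. In the latter situation $N$ is a graph with four edges. The
edges through $n$ and through $-n$ are reversed by $\rho_n$. So they are
distinct, each joins $q$ to $\rho_nq$, and together they form a Jordan
curve $\Gamma$. Thus each $n$ belongs to exactly one of the following sets.
\begin{itemize}
\item[$\sA$:] $N^0$ is a smooth circle and $N=N^0$.
\item[$\sB$:] $N^0$ is a smooth circle and $N\ne N^0$.
\item[$\sX$:] $N$ consists of four edges from $q$ to $\rho_nq$.
\item[$\sL,\sR$:] $N$ consists of $\Gamma$, a loop at $q$ and a loop at
$\rho_nq$. When $\Gamma$ is followed from $n$ through $q$ to $-n$, the loop
at $q$ lies on the left ($\sL$) or on the right ($\sR$), seen from outside
the sphere. This does not depend on which of the two points is called $q$.
\item[$\sT_\pm$:] $N$ is connected, and its only singular point is a zero
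of order $3$ at $\pm n$.
\end{itemize}

{\it Step 2: a section away from $\sT_\pm$.} The sets
$\sT_\pm=\{n:\nabla w_n(\pm n)=0\}$ are compact and disjoint. Let $M$ be
the complement of their union. The sets $\sA$ and $\sB$ are open, since
regular nodal circles and changes of sign persist under perturbation.

A zero of order $2$ is a nondegenerate saddle. When $n$ is moved slightly,
the two saddles persist and have opposite critical values. If these values
are zero, $N$ changes by an isotopy. Otherwise both crossings are resolved,
and the new point lies in $\sA\cup\sB$. If we start in $\sX$, the two
positive domains merge at one saddle and the two negative domains merge at
the other, so the new point lies in $\sA$. It follows that $\sA\cup\sX$ is
open, and that $\sL$ and $\sR$ are closed in $M$.

Choose a continuous real function $\beta$ on $\sB\cup\sL\cup\sR$ with
$\beta=0$ on $\sR$ and $\beta=2\pi$ on $\sL$. Put $\beta=0$ on
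$\sA\cup\sX$. Then $e^{i\beta}$ is continuous on $M$, and so is the unit
section
$$
\Xi=e^{-i\beta}\,\xi_+\otimes\xi_-,\qquad\text{where }\
\xi_\pm(n)=\frac{\nabla w_n(\pm n)}{|\nabla w_n(\pm n)|}\in n^\perp .
$$

{\it Step 3: the nodal sets for $n$ near $\sT_+$.} If $n\in\sT_+$, then $N$
consists of three loops at $n$. The loop through $-n$ is invariant, so it
joins two opposite arcs at $n$. Each of the other two loops joins adjacent
arcs, and exactly one of the two sectors enclosed in this way is positive.
Let $\tau(n)$ be the unit vector bisecting that sector. Orthogonal
projection onto $n^\perp=\mathbf C\tau(n)$ gives a complex coordinate $z$
near $n$, in which
$$
w_n=c\operatorname{Re}z^3+O(|z|^5),\qquad c>0 .
$$
Denote the direction $\arg z=k\pi/6$ by $r_k$. Outside a small disc
$|z|<r$, the set $N$ consists of three regular arcs, which join
\begin{equation}\label{outer}
r_1\text{ to }r_{-1},\qquad r_5\text{ to }r_{-5},\qquad
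r_3\text{ to }r_{-3}\ \text{ (through $-n$)}.
\end{equation}
These arcs persist when $n$ is moved slightly, and the cubic term depends
continuously on $n$. So $\tau$ is continuous on $\sT_+$. Extend it to a
continuous unit vector field on a neighborhood $U$ of $\sT_+$, and write
$\xi_+=e^{i\vartheta}\tau$ on $U\setminus\sT_+$. We claim that, if $U$ is
small enough, then in $U\setminus\sT_+$
\begin{equation}\label{angle}
\begin{gathered}
e^{i\vartheta}\ne1\ \text{ on }\sB\cup\sL\cup\sR,\qquad
e^{i\vartheta}\ne-1\ \text{ outside }\sB,\\
\sin\vartheta>0\ \text{ on }\sR,\qquad \sin\vartheta<0\ \text{ on }\sL .
\end{gathered}
\end{equation}

By compactness it suffices to consider $n_j\in M$ with $n_j\to n\in\sT_+$
and $e^{i\vartheta(n_j)}\to e^{i\vartheta_0}$. In the coordinate $z$ given
by $\tau(n_j)$, the function $w_{n_j}$ is odd. Hence
$$
w_{n_j}=c\,\delta_j^2\operatorname{Re}(e^{-i\vartheta(n_j)}z)+p_j(z)
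+O(|z|^5),
$$
where $0<\delta_j\to0$, the cubic forms $p_j$ tend to
$c\operatorname{Re}z^3$, and the remainder can be differentiated uniformly
in $j$. Let $r$ be small and $j$ large. In the annulus
$10\delta_j\le|z|\le r$ the term $c\operatorname{Re}z^3$ dominates, so the
nodal set there consists of six regular arcs which cross the annulus near
the directions $r_{\pm1},r_{\pm3},r_{\pm5}$. Outside, they are joined as in
\eqref{outer}. Inside, we have
$$
\frac{w_{n_j}(\delta_jz)}{c\,\delta_j^3}\longrightarrow
H(z)=\operatorname{Re}(z^3+e^{-i\vartheta_0}z)
\quad\text{in }C^2(\{|z|\le10\}).
$$
The function $H$ has two nondegenerate saddles, with values
$\pm\frac2{3\sqrt3}\sin\frac{3\vartheta_0}2$. So the nodal set of $w_{n_j}$
in the inner disc is isotopic to that of $H$, except that crossings may be
resolved. Crossings can occur only if $\vartheta_0\in\frac{2\pi}3\mathbf Z$.
Write $z=z_1+iz_2$.
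\begin{itemize}
\item If $\vartheta_0=\pi$, then $H=z_1(z_1^2-3z_2^2-1)$. Its nodal set
makes the same three connections as \eqref{outer}. We get three circles, so
$n_j\in\sB$.
\item If $\vartheta_0=0$, then $H=z_1(z_1^2-3z_2^2+1)$. The line from $r_3$
to $r_{-3}$ is crossed by an arc from $r_1$ to $r_5$ and by an arc from
$r_{-1}$ to $r_{-5}$. With \eqref{outer} this gives four edges between the
two crossings, so $n_j\in\sX\cup\sA$.
\item If $\vartheta_0=2\pi/3$, the last picture is rotated by $2\pi/3$. The
ray $r_1$ is crossed at a point $q$ by an arc from $r_{-1}$ to $r_3$. The
branches from $q$ towards $r_1$ and $r_{-1}$ close up to a loop. The curve
$\Gamma$ runs from $0$ to $q$ and leaves towards $r_3$, with the loop on
its right. So $n_j\in\sR\cup\sA\cup\sB$.
\item If $\vartheta_0=-2\pi/3$, we get the mirror image, so
$n_j\in\sL\cup\sA\cup\sB$.
\end{itemize}
This proves \eqref{angle}.

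\smallskip
{\it Step 4: extension across $\sT_\pm$.} Define $\varphi$ on
$U\setminus\sT_+$ as follows. On $\sB\cup\sL\cup\sR$, take
$\vartheta\in(0,2\pi)$ and put $\varphi=\vartheta-\beta$. Outside $\sB$,
take $\vartheta\in(-\pi,\pi)$ and put $\varphi=\vartheta$. Both sets are
relatively closed. By \eqref{angle}, the two definitions are continuous and
agree on $\sL\cup\sR$. So $\varphi$ is a continuous real function, and
$\Xi=e^{i\varphi}\tau\otimes\xi_-$. The section $\tau\otimes\xi_-$ is
continuous on all of $U$. We multiply $\varphi$ by a cutoff function which
is $0$ near $\sT_+$ and $1$ outside a compact subset of $U$. The modified
unit section extends across $\sT_+$.

To treat $\sT_-$, compose each $w_n$ with the reflection in $n^\perp$. This
interchanges $\xi_+$ with $\xi_-$ and $\sT_+$ with $\sT_-$. It reverses
both the orientation of $S^2$ and the direction of $\Gamma$, so it
preserves each of $\sA,\sB,\sX,\sL,\sR$. Thus $\Xi$ is unchanged, and the
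same argument applies near $\sT_-$. We obtain a unit section on all of
$S^2$, a contradiction.
\end{proof}

We return to the function $v$ of \eqref{lam}.

\begin{lemma}\label{lax}
The function $v$ is axially symmetric.
\end{lemma}

\begin{proof}
By Lemma \ref{lturn} we may assume $v(-x_1,-x_2,x_3)=v(x)$. After a
rotation about the $x_3$-axis we also have $\int vx_1x_2=0$. Let
$$
\Omega=\{x\in S^2:\ x_1>0,\ x_2>0\}.
$$
The function $w=v(x)-v(x_1,-x_2,x_3)$ is odd in $x_1$ and in $x_2$, and
$\int_\Omega wx_1x_2=0$. If $w\not\equiv0$, it changes sign in $\Omega$,
and Lemma \ref{lmass} gives $2\pi\lambda\ge16\pi$, which is false. Hence
$v$ is even in $x_1$ and in $x_2$.

Let $Q_\Omega$ be the form $Q$ with the integral taken over $\Omega$. By
odd extension and \eqref{stab},
\begin{equation}\label{lune}
Q_\Omega\ge0\quad\text{on }H_0^1(\Omega).
\end{equation}
Write $x=(\sin r\cos\theta,\sin r\sin\theta,\cos r)$, so that
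$\Omega=\{0<\theta<\pi/2\}$. We have $\cL v_\theta=0$, and $v_\theta=0$ on
$\partial\Omega$. If $v_\theta\equiv0$ we are done. Otherwise $v_\theta$ is
a first Dirichlet eigenfunction, by \eqref{lune}. Interchanging $x_1$ and
$x_2$ if necessary, we may assume $v_\theta<0$ in $\Omega$.

We show that $Y_0=(x_2\partial_3-x_3\partial_2)v$ then vanishes
identically. Suppose not. The function $Y_0$ is even in $x_1$ and odd in
$x_2$, and $\cL Y_0=0$. It changes sign in $\{x_2>0\}$, because
$\int x_2Y_0=\int x_3v=0$. So the lowest eigenvalue of $\cL$ in this
symmetry class is negative. Hence the class contains a two-dimensional
space $\mathcal Y$ of smooth functions on which $Q\le0$.

For $Y\in\mathcal Y\setminus\{0\}$ put
$$
Z(r,\theta)=\frac12\int_0^\pi Y(r,\theta+s)\,ds,\qquad
W=x_1\partial_\theta\Big(\frac Z{x_1}\Big)=Z_\theta+Z\tan\theta .
$$
Since $Y(r,\theta+\pi)=-Y(r,\theta)$, we have $Z_\theta=-Y$. The function
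$Z$ is smooth on $S^2$, odd in $x_1$ and even in $x_2$. Its Darboux
transform $W$ is therefore smooth, and vanishes on $\partial\Omega$. Direct
computation gives
\begin{gather*}
Y^2=Z^2+W^2-(Z^2\tan\theta)_\theta,\qquad
Y_r^2=Z_r^2+W_r^2-(Z_r^2\tan\theta)_\theta,\\
Z_{\theta\theta}+Z=W_\theta-W\tan\theta .
\end{gather*}
We square the third identity, integrate by parts in $\theta$ and use the
first. All boundary terms vanish, and we find
$$
\int_0^{\pi/2}Y_\theta^2\,d\theta=\int_0^{\pi/2}
\Big(Z_\theta^2+W_\theta^2+\frac{2W^2}{\cos^2\theta}\Big)d\theta .
$$
Together these identities yield
$$
Q_\Omega(Y)=Q_\Omega(Z)+Q_\Omega(W)+\int_\Omega\frac{2W^2}{x_1^2}
-\lambda\int_\Omega e^vv_\theta Z^2\tan\theta .
$$
By \eqref{lune} and $v_\theta<0$, it follows that $Q(Z)<Q(Y)\le0$. Now
choose $Y\ne0$ in $\mathcal Y$ with $\int e^vZx_1=0$. The other conditions
in \eqref{stab} hold for $Z$, because $Z$ is odd in $x_1$. So $Q(Z)\ge0$, a
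contradiction.
\end{proof}

From now on $v=v(x)$, where $x=x_3\in[-1,1]$, and $v$ solves \eqref{ode}.
We shall use the following elementary fact several times. Let
$h\not\equiv0$ and $g$ be continuous on $[0,1]$, with $g$ strictly
monotone. Then
\begin{equation}\label{osc}
\int_0^1h=\int_0^1gh=0\quad\Longrightarrow\quad
h\text{ changes sign at least twice.}
\end{equation}
Otherwise $(g-g(x_0))h$ would have one sign for a suitable $x_0$.

\begin{lemma}\label{leven}
The function $v$ is convex and even on $[-1,1]$.
\end{lemma}

\begin{proof}
Differentiating \eqref{ode} twice, we find that $Y=x_1x_2v''(x_3)$
satisfies $\cL Y=\lambda e^vv'^2x_1x_2$. The right side is positive almost
everywhere in $\Omega$. We test with $Y^-=\max(-Y,0)$ and use \eqref{lune}:
$$
\lambda\int_\Omega e^vv'^2x_1x_2Y^-=-Q_\Omega(Y^-)\le0 .
$$
Hence $Y^-=0$ in $\Omega$, that is, $v''\ge0$.

The function $w=v(x)-v(-x)$ satisfies $\Delta w+Vw=0$, where
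$$
V(x)=\lambda\int_0^1e^{sv(x)+(1-s)v(-x)}\,ds .
$$
Here $V$ is even and strictly convex, so it increases strictly on $[0,1]$.
By \eqref{mom}, $\int_0^1xw=\int_0^1xVw=0$. Suppose $w\not\equiv0$. By
\eqref{osc}, $w$ has three distinct nodal intervals $K_1,K_2,K_3$ in
$(0,1)$. The functions $\zeta=\sum_jc_jw\mathbf 1_{\{|x|\in K_j\}}$ are odd
and axially symmetric. We can choose $\zeta\ne0$ among them with
$\int e^v\zeta=\int e^v\zeta x_3=0$, and then \eqref{stab} applies. But
$\int|\nabla\zeta|^2=\int V\zeta^2$ and $\zeta^2$ is even, so
$$
Q(\zeta)=\int_{S^2}
\Big(V-\lambda\,\frac{e^{v(x)}+e^{v(-x)}}2\Big)\zeta^2<0
$$
by the convexity of the exponential (compare \cite{Pa}). Thus $w\equiv0$.
\end{proof}

We can now finish the proof of Theorem \ref{th}. Since $v\ne0$, the
uniqueness result quoted after \eqref{mf} gives $\lambda>4$. By Lemmas
\ref{lode} and \ref{leven}, $v=v_\lambda$. So $u$ is a rotation of
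$u_\lambda$, and $\Phi'(E(u))=2/\lambda$. In view of \eqref{lam}, this
forces $\epsilon=0$.

Consequently, for $\epsilon>0$ the minimizer of $J_\epsilon$ is $0$, and
$J_\epsilon\ge0$ on $O$. Letting $\epsilon\to0$ gives \eqref{main}. If
$u\ne0$ gives equality in \eqref{main}, it minimizes $J_0$, and so it is a
rotation of some $u_\lambda$. The converse holds by the definition of
$\Phi$. It remains to prove Lemma \ref{lode}.

\begin{proof}[Proof of Lemma \ref{lode}]
Integrals without limits are now over $[0,1]$. For a smooth even solution
of \eqref{ode} put
$$
f=e^v,\qquad G=(1-x^2)v',\qquad \sigma=v''-\tfrac12v'^2 .
$$
The function $G$ is the one used in \cite{GW}, and $\sigma$ is the axially
symmetric form of the Schwarzian tensor used in \cite{CGMZ}. We have
$G'=\lambda(1-f)$ and $\int f=1$. Differentiating \eqref{ode} and
eliminating $f$ gives $(1-x^2)\sigma'-4x\sigma=(2-\lambda)v'$. Hence
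\begin{align}
(1-x^2)^2\sigma&=(\lambda-2)\int_x^1G,\label{s1}\\
\big((1-x^2)^3\sigma'\big)'&=(1-x^2)^2\big((6-\lambda)v''-2v'^2\big),
\label{s2}\\
(6-\lambda)\int(1-x^2)^2v''&=2\int G^2.\label{s3}
\end{align}
Let $\mathcal C$ be the set of pairs $(\lambda,v)$ such that $4<\lambda<6$
and $v$ is a nonzero even convex solution. For such a pair, $v'>0$ on
$(0,1]$, and $G$ is positive and concave on $(0,1)$. The maximum of $G$ is
at the point $x_*$ where $f=1$. By \eqref{s1}, $\sigma>0$ on $[0,1]$, and
so $v''>0$ there.

\smallskip
{\it Step 1: $v''/f$ and $(f-1)/v''$ increase strictly on $[0,1]$.} The
function $K=(1-x^2)^3\sigma'$ vanishes at $0$ and $1$. By \eqref{s2},
$$
\big((1-x^2)^{-2}K'\big)'=(6-\lambda)\sigma'-(\lambda-2)v'v'' .
$$
So $K$ has no nonpositive interior minimum. Thus $\sigma'>0$ on $(0,1)$,
and $(v''/f)'=\sigma'/f>0$. Next,
$$
\Big(\frac{f-1}{v''}\Big)'=\frac{v'v''-(f-1)\sigma'}{(v'')^2},
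$$
which is positive on $(0,x_*]$. On $(x_*,1)$ the function $G$ decreases, so
\eqref{s2} gives $K\le2(1-x)G^2$, that is, $\sigma'\le2v'^2/(1+x)$. Also
$\lambda(f-1)\le2xv'$ by \eqref{ode}. Therefore
$(f-1)\sigma'\le\frac2\lambda v'^3<\frac12v'^3<v'v''$ on $(x_*,1)$.

\smallskip
{\it Step 2: nondegeneracy.} We use comparison functions in the manner of
\cite{Kw}. Let $\psi$ be the solution of $\cL\psi=0$ on $[0,1]$ which is
regular at $1$, with $\psi(1)=1$. For smooth $T$ and $a\in[0,1)$,
\begin{equation}\label{green}
\int_a^1\psi\,\cL T=(1-a^2)(\psi T'-T\psi')(a).
\end{equation}
From \eqref{ode} we compute
$$
\cL v=-\lambda(f\ln f-f+1),\qquad \cL G=2\lambda x(1-f),\qquad
\cL(xv')=-2v''.
$$
Taking $T=v$ and $a=x_*$ in \eqref{green}, we see that $\psi$ has a zero in
$(x_*,1)$. Let $z$ be the largest one, so that $\psi'(z)>0$. Put
$c=(f(z)-1)/v''(z)>0$ and $T=(1-x^2-\lambda czx)v'$. By Step 1,
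$$
\cL T=2\lambda v''\Big(cz-x\,\frac{f-1}{v''}\Big)
$$
is positive on $[0,z)$ and negative on $(z,1]$. So \eqref{green} with $a=z$
gives $T(z)>0$, and hence $T\ge0$ on $[0,z]$. If $\psi$ had a next zero
$a\in[0,z)$, the left side of \eqref{green} would be negative and the right
side nonnegative. Thus $z$ is the only zero of $\psi$ in $[0,1]$.

With $a=0$, the choices $T=xv'$ and $T=1$ give
\begin{equation}\label{orth}
\int v''\psi=0,\qquad \lambda\int f\psi=\psi'(0).
\end{equation}
Since $v''/f$ is strictly monotone, \eqref{osc} shows that
$\psi'(0)\ne0$. So $\cL$ is invertible on even axially symmetric functions.
The condition $v''>0$ is open. By the implicit function theorem,
$\mathcal C$ is locally a smooth curve parametrized by $\lambda$.

\smallskip
{\it Step 3: existence and uniqueness.} Let $f_0=f(0)$, $f_1=f(1)$,
$y=f^{-1/2}$ and $m(x)=\int_0^xf$, so that $G=\lambda(x-m)$. The function
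$y$ is decreasing and concave, since $y''=-y\sigma/2$. By concavity
$G(s)\le sG(x)/x$ for $s\ge x$, so \eqref{s1} gives
$0<y''/y'=\sigma/v'\le2/x$. Hence
\begin{equation}\label{yp}
x^2|y'(1)|\le|y'(x)|\le|y'(1)|=\frac\lambda4\,\frac{f_1-1}{\sqrt{f_1}},
\end{equation}
where the equality is \eqref{ode} at $x=1$. In particular
$y(0)\ge|y'(1)|/3$. So a positive lower bound for $f_0$ gives an upper
bound for $f$, and then bounds for $v$ in every $C^k$.

Comparing $y$ with its chords on $[0,x]$ and on $[0,1]$, we get
\begin{equation}\label{mb}
m(x)\le\sqrt{f_0f(x)}\le\frac{f_0}{1-x}.
\end{equation}
At $x=0$, \eqref{s1} reads $1-f_0=(\lambda-2)(\frac12-\int m)$. With
\eqref{mb} and $m\le1$, this yields
\begin{equation}\label{l4}
0<\lambda-4=2(\lambda-2)\int m-2f_0\le8f_0(1+|\ln f_0|).
\end{equation}
Thus every sequence in $\mathcal C$ with $\lambda_j\to\lambda\in(4,6]$ has
a smoothly convergent subsequence. If $\lambda<6$, the limit is nonzero,
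because $\Delta+\lambda$ is invertible. If $\lambda=6$, the limit is zero
by \eqref{s3}. Together with Step 2, the first case shows that
$\mathcal C\to(4,6)$ is a finite covering.

On even axially symmetric functions, the kernel of $\Delta+6$ is spanned by
$P_2=(3x^2-1)/2$. By the theorem on bifurcation from a simple eigenvalue
\cite{CR}, the nonzero even solutions near $(6,0)$ form one smooth curve
\begin{equation}\label{bif}
v=sP_2+O(s^2),\qquad \lambda=6-\tfrac67s+O(s^2),
\end{equation}
where the coefficient $\frac67$ comes from \eqref{s3}. These solutions are
convex for small $s>0$. So the covering has exactly one sheet,
$\lambda\mapsto v_\lambda$.

\smallskip
{\it Step 4: monotonicity of the energy.} The function
$\zeta=\partial_\lambda v_\lambda$ is even, $\cL\zeta=f-1$, and
$\int f\zeta=0$. Since $t_\lambda=\frac14\int(1-x^2)v'^2$,
\begin{equation}\label{dt}
\frac{dt_\lambda}{d\lambda}=\frac\lambda2\int(f-1)\zeta
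=-\frac\lambda2\int\zeta .
\end{equation}
Suppose $\int\zeta=0$. By Step 1, $(f-1-cv'')\psi>0$ except at $z$. By
\eqref{orth}, $\int_a^1v''\psi\ge0$ for all $a\in[0,1)$. So \eqref{green}
gives
$$
(1-a^2)(\psi\zeta'-\zeta\psi')(a)=\int_a^1(f-1)\psi>0 .
$$
Hence $\zeta(z)<0$, and $\zeta/\psi$ is strictly monotone on $[0,z)$ and on
$(z,1]$. So $\zeta$ has at most one zero on each side of $z$. By
\eqref{osc} it has exactly two zeros, with signs $+,-,+$. Subtract from
$f\ln f$ the affine function of $f$ which agrees with it at these two
zeros. By strict convexity, the difference also has signs $+,-,+$. Since
$\int\zeta=\int f\zeta=0$, we get $\int\zeta f\ln f>0$. On the other hand,
$$
-\lambda\int\zeta f\ln f=\int\zeta\,\cL v=\int v\,\cL\zeta=\int(f-1)v>0 .
$$
This contradiction shows that $dt_\lambda/d\lambda$ never vanishes. It is
negative, since $t_\lambda\to0$ as $\lambda\to6$. Moreover \eqref{dt} gives
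$\Phi'(t_\lambda)=2/\lambda$.

\smallskip
{\it Step 5: the two ends.} Along \eqref{bif} we have
$t_\lambda=\frac3{10}s^2+O(s^3)$ and
$\frac2\lambda=\frac13+\frac s{21}+O(s^2)$. Integration gives the first
line of \eqref{asy}.

Now let $\lambda\to4$. Then $f_0\to0$. Otherwise a subsequence would
converge to a solution with $\lambda=4$, which is nonzero because
$\Delta+4$ is invertible, and there is no such solution. By \eqref{mb},
$G\to4x$ boundedly, and locally uniformly on $[0,1)$. Hence
\begin{equation}\label{a1}
\int v-\ln f_0=\int\frac G{1+x}\longrightarrow4(1-\ln2).
\end{equation}
Also $\sqrt{f_0}\,y\to1-x^2$ in $C^1_{\rm loc}[0,1)$, and \eqref{yp} then
shows that $\sqrt{f_0}\,|y'(1)|\to2$.

Take $m\in[0,1]$ as the independent variable. Then
$\frac d{dm}\sqrt{f_0f}=\sqrt{f_0}\,|y'|$. For fixed $m>0$ the
corresponding point $x$ tends to $1$. So by \eqref{yp} this derivative
tends to $2$ boundedly, and $\sqrt{f_0f}\to2m$ uniformly. By \eqref{mb} and
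dominated convergence,
\begin{equation}\label{a2}
\int fv+\ln f_0=\int_0^1\ln(f_0f)\,dm\longrightarrow2\ln2-2 .
\end{equation}
From \eqref{l4}, \eqref{a1} and \eqref{a2} we obtain
$t_\lambda=\frac\lambda4\int(f-1)v=-2\ln f_0+O(1)\to\infty$, and
$$
\frac{t_\lambda}2-\Phi(t_\lambda)
=\frac12\int(f+1)v+\frac{\lambda-4}8\int(f-1)v\longrightarrow1-\ln2 .
$$
Finally, \eqref{l4} gives
$\frac12-\Phi'(t)=\frac{\lambda-4}{2\lambda}=O(te^{-t/2})$. Integrating
from $t$ to $\infty$ gives the second line of \eqref{asy}.
\end{proof}

This completes the proof of Theorem \ref{th}.

\begin{proof}[Proof of Corollary \ref{cor}]
There is a conformal map $\gamma$ of $S^2$ such that
$\tilde u=u\circ\gamma+\frac12\ln|\det d\gamma|$ lies in $O$ after adding a
constant, and the left side of the inequality is the same for $u$ and
$\tilde u$ (\cite{On}, \cite{CY}). Up to a constant,
$\tilde u\circ\gamma^{-1}=u-\phi_a$ for some $a$, so $E(\tilde u)\ge d$.
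Since $t-\Phi(t)$ is increasing, the inequality follows from \eqref{main}.

We have $\phi_a=a\cdot x+O(|a|^2)$ in $H^1$ as $a\to0$, and
$E(\phi_a)\to\infty$ as $|a|\to1$. Hence
$E(\phi_a-a\cdot x)^{1/2}\le CE(\phi_a)$ for all $|a|<1$. As $u_\lambda$ is
even, it follows that
$$
E(u_\lambda-\phi_a)\ge t_\lambda+\big(1-2C\sqrt{t_\lambda}\,\big)E(\phi_a).
$$
So for $u=u_\lambda$ with $t_\lambda$ small we have $d=t_\lambda$, and
equality holds.
\end{proof}

\begin{remark}
Questions (I) and (II) also make sense when the center of mass of $e^{2u}$
is prescribed and nonzero, as in \cite{CG}. The multiplier $\ell$ then need
not vanish. Lemma \ref{lturn} uses the invariance of the equation under all
rotations, so our argument does not cover that case.
\end{remark}

\end{document}
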